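\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ques}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\del}{\partial}
\DeclareMathOperator{\tb}{tb}
\DeclareMathOperator{\rot}{rot}

\begin{document}

\title{Stein Homology Cobordisms of Contact 3--Manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that finitely many homotopic contact structures on a closed 3--manifold admit Stein cobordisms to a common contact 3--manifold, each of which deformation retracts onto its negative end. This extends a theorem of Lazarev to dimension three. The same method shows that every contact 3--manifold becomes Stein fillable after the attachment of one homotopically cancelling pair of Stein handles, and it classifies contact 3--manifolds up to Stein homology cobordism. As an application, we find contractible Stein domains which embed symplectically only in closed 4--manifolds with arbitrarily large $b_2^+$.
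\end{abstract}

\maketitle

\section{Introduction}\label{s:intro}

In \cite{EH} Etnyre and Honda studied the relation which holds between two contact 3--manifolds when there is a Stein cobordism from the first to the second. They showed that an overtwisted manifold is Stein cobordant to every contact 3--manifold, and that every contact 3--manifold is Stein cobordant to a Stein fillable one. These cobordisms are usually topologically large. In higher dimensions much more is known.

\begin{thm}[\cite{La}, Theorem~1.8]\label{t:lazarev}
Let $\xi_1,\ldots,\xi_k$ be contact structures on a closed manifold $Y$ of dimension at least five which are homotopic as almost contact structures. Then there are smoothly trivial Weinstein cobordisms from the manifolds $(Y,\xi_i)$ to a single contact manifold. \qed
\end{thm}

Taken literally, this fails in dimension three. Consider the standard structure $\xi_{st}$ on $S^3$ and the overtwisted structure homotopic to it. The common positive end would be fillable, hence standard. The boundary of an overtwisted disk would then flow up to a slice Legendrian knot with $\tb=0$, against the slice--Bennequin inequality \cite{Ru}. Lazarev obtains a weaker 3--dimensional statement, in which the cobordisms consist of 2--handles and so are not homologically trivial \cite[Corollary~1.13]{La}.

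By the $s$--cobordism theorem, however, a Weinstein cobordism of dimension at least six is smoothly trivial exactly when the inclusion of its negative end is a simple homotopy equivalence. The obstruction above says nothing about this form of the conclusion. Thus \cite{La} leaves open the following problem, which we formulate as:

\begin{ques}\label{q:main}
Let $\xi_1,\ldots,\xi_k$ be homotopic contact structures on a closed 3--manifold $Y$. Are there Stein cobordisms $Z_i$ from $(Y,\xi_i)$ to a single contact 3--manifold such that each inclusion $Y\subset Z_i$ is a simple homotopy equivalence?
\end{ques}

We shall see that the answer is yes. Lazarev's proof rests on the existence of a smoothly trivial Weinstein cobordism from the overtwisted structure to any other in the same homotopy class \cite{CMP}, and this is just what is missing in dimension three. We replace it with a single example. The contact boundary of the Akbulut cork is the positive end of a Stein homology cobordism from an \emph{overtwisted} 3--sphere. Using Lazarev's device of stacking cobordisms, this example allows one to remove an overtwisted sphere from the negative end of any Stein cobordism, at the cost of one cork twist.

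Our 3--manifolds are closed and oriented, and connected unless otherwise stated. Contact structures are positive and cooriented. An \emph{almost complex cobordism} from $(Y_-,\eta_-)$ to $(Y_+,\eta_+)$ is a cobordism with an almost complex structure whose complex tangencies along $Y_\pm$ are homotopic to the oriented plane fields $\eta_\pm$.

\begin{defn}
A \emph{Mazur cobordism} from $Y$ is obtained from $Y\times[0,1]$ by attaching a 1--handle, and then a 2--handle along a knot which is homotopic in $Y\#(S^1\times S^2)$ to a circle running exactly once over the 1--handle.
\end{defn}

Homotoping the attaching map shows that the inclusion of $Y$ in a Mazur cobordism is a simple homotopy equivalence. Our main result is:

\begin{thm}\label{t:main}
Let $\eta$ be an oriented plane field on a 3--manifold $Y$. For $i=1,\ldots,k$ let $X_i$ be a connected almost complex cobordism from a contact 3--manifold $(Y_i,\xi_i)$, possibly empty, to $(Y,\eta)$. Suppose that each $X_i$ has a handle decomposition without 3-- and 4--handles. Then there are
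\begin{itemize}
\item a composition $R$ of $k$ Mazur cobordisms, from $Y$ to a 3--manifold $Y'$,
\item a contact structure $\xi'$ on $Y'$, and
\item Stein cobordisms $Z_i$ from $(Y_i,\xi_i)$ to $(Y',\xi')$
\end{itemize}
such that $Z_i$ is homeomorphic to $X_i\cup_Y R$ relative to the boundary.
\end{thm}

For $k=1$ and $Y_1=\emptyset$ this is essentially due to Akbulut and Matveyev \cite{AM2}; see also \cite{AY}. What is new is that the negative ends carry arbitrary prescribed contact structures, and that all the positive ends agree as contact manifolds. Taking $X_i=Y\times[0,1]$, and recalling that simple homotopy type is a topological invariant, we obtain:

\begin{cor}\label{c:answer}
Question~\ref{q:main} has an affirmative answer. In particular, if the boundaries of Stein domains $W_1,\ldots,W_k$ are homotopic contact structures on the same 3--manifold, then the $W_i$ are deformation retracts of larger Stein domains with contactomorphic boundaries. \qed
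\end{cor}

Mukherjee \cite{Mu} showed that one algebraically cancelling pair of smooth handles turns any 3--manifold into one that carries a Stein fillable contact structure. The next statement strengthens both his existence result and that of Etnyre and Honda. It also shows that, at the price of one more Mazur cobordism, the structure $\xi'$ of Theorem~\ref{t:main} can be made Stein fillable.

\begin{thm}\label{t:fillable}
Every contact 3--manifold admits a Stein Mazur cobordism to a Stein fillable contact 3--manifold.
\end{thm}

Next we determine the equivalence relation generated by Stein homology cobordisms. It turns out to retain no contact information beyond the plane field. Homology is taken with integer coefficients, and $\Theta^3_\Z$ denotes the smooth homology cobordism group.

\begin{thm}\label{t:classes}
Two contact 3--manifolds admit Stein homology cobordisms to a common contact 3--manifold if and only if there is an almost complex homology cobordism between them. Consequently, Stein and Liouville homology cobordisms generate the same equivalence relation, and the classes of contact homology spheres form, under connected sum, a group isomorphic to $\Theta^3_\Z\oplus\Z$.
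\end{thm}

Our last result is a rigidity statement. Every Stein domain embeds in a closed symplectic 4--manifold \cite{LM}, and every contact 3--manifold has concave fillings with arbitrarily large $b_2^+$ \cite{KO}. Mark and Tosun \cite{MT1,MT2} found obstructions to embeddings in particular symplectic 4--manifolds, such as $\R^4$. We obtain an obstruction that depends on the ambient manifold only through $b_2^+$.

\begin{thm}\label{t:caps}
For every $N$ there is a contractible Stein domain $C_N$, which embeds smoothly in $\R^4$, such that every strong concave filling of $\del C_N$ has $b_2^+\geq N$. In particular, $C_N$ does not embed symplectically in any closed symplectic 4--manifold with $b_2^+<N$.
\end{thm}

Section~\ref{s:background} collects the facts we need about plane fields and Stein cobordisms. In Section~\ref{s:aux} we construct the basic example and show how to remove overtwisted spheres. Theorems~\ref{t:main}, \ref{t:fillable} and~\ref{t:classes} are proved in Section~\ref{s:proofs}, and Theorem~\ref{t:caps} in Section~\ref{s:caps}.

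\section{Plane fields and Stein cobordisms}\label{s:background}

\subsection*{Plane fields}

Homotopy classes of almost complex structures along a 3--manifold correspond to homotopy classes of oriented plane fields, so almost complex cobordisms can be composed. Two plane fields which induce the same spin$^c$ structure differ, up to homotopy, by a connected sum with a plane field on $S^3$.

On a homology sphere, homotopy classes of plane fields are classified by
\[
\theta(\eta)=c_1^2(X)-2\chi(X)-3\sigma(X),
\]
where $X$ is any almost complex 4--manifold bounding $(Y,\eta)$ \cite[\S4]{Go}. This invariant takes exactly the values in $2+4\Z$. It satisfies $\theta(\xi_{st})=-2$ and $\theta(\eta\#\eta')=\theta(\eta)+\theta(\eta')+2$, and it is visibly preserved by almost complex homology cobordisms.

\begin{thm}[\cite{El1}]\label{t:ot}
Every homotopy class of oriented plane fields on a 3--manifold contains exactly one isotopy class of overtwisted contact structures. \qed
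\end{thm}

We write $O$ for the 3--sphere with the overtwisted structure homotopic to $\xi_{st}$.

\subsection*{Stein cobordisms}

A 4--dimensional cobordism is Stein precisely when it can be built from Weinstein handles of index at most two \cite{El2,Go,CE}, and we always use this description. A 1--handle is attached along two Darboux balls. A 2--handle is attached along a Legendrian knot with framing one less than the contact framing. We only keep track of the smooth cobordism and of the contact structures on its ends. These data are unchanged by contact isotopies of the attaching regions.

Contact $(+1)$--surgery can be undone by a Legendrian surgery \cite[Proposition~8]{DG}. Suppose that $\xi$ is obtained from $(S^1\times S^2,\xi_{st})$ by contact $(\pm1)$--surgeries on oriented Legendrian knots $L_j$ with meridians $\mu_j$. For either sign, the section of the contact planes given by the direction of $L_j$ extends over the new solid torus. Therefore, up to an overall sign,
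\begin{equation}\label{e:euler}
PD\,c_1(\xi)=\sum_j\rot(L_j)\,[\mu_j];
\end{equation}
see \cite[Proposition~2.3]{Go} and \cite[\S3]{DGS}.

We use two existence theorems for cobordisms with overtwisted negative end.

\begin{thm}[\cite{EH}, Theorem~1.2]\label{t:EH}
There is a Stein cobordism from any overtwisted contact 3--manifold to any contact 3--manifold. \qed
\end{thm}

\begin{thm}[\cite{CE}, Theorem~13.1]\label{t:CE}
Let $X$ be an almost complex cobordism from an overtwisted contact 3--manifold $(M,\xi)$ to $(Y,\eta)$, built from 1-- and 2--handles. Then $X$ is a Stein cobordism from $(M,\xi)$ to the overtwisted contact structure on $Y$ homotopic to $\eta$. \qed
\end{thm}

The positive end is overtwisted because the Weinstein structure of \cite{CE} can be taken flexible. In dimension four this means that the attaching circles miss an overtwisted disk.

\section{Auxiliary results}\label{s:aux}

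We begin with the example. The contractible manifold which appears in it is the one of Mazur and Akbulut \cite{Ak}. The knots $Q$ and $\ell$ are those that Akbulut and Matveyev \cite{AM1} used to show that this manifold is a cork.

\begin{prop}\label{p:example}
There are a contact homology sphere $(\Sigma,\zeta)$, a Stein Mazur cobordism $A$ from $(S^3,\xi_{st})$ to $(\Sigma,\zeta)$, and a Stein Mazur cobordism $B$ from $O$ to $(\Sigma,\zeta)$.
\end{prop}

\begin{proof}
We use front diagrams for $(S^1\times S^2,\xi_{st})$ in the standard form of \cite{Go}. The left and right sides of the diagram are joined by a 1--handle, and strands are numbered from the top. Define a Legendrian knot $Q$ as follows, reading from left to right:
\begin{enumerate}
\item start with three strands, and insert a left cusp between the first two;
\item of the resulting five strands, let the first cross the second and the third cross the fourth;
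\item join the second and third strands by a right cusp;
\item let the lower two of the remaining three strands cross.
\end{enumerate}
Orient $Q$ so that, at the 1--handle, the top strand points left and the other two point right. Then $Q$ runs algebraically once over the 1--handle. All three crossings are positive, and one cusp is traversed upwards and the other downwards. Hence $\tb(Q)=2$ and $\rot(Q)=0$.

Closing up the diagram by three parallel arcs gives a knot $\widehat Q\subset S^3$. Seifert's algorithm produces four disks and three bands, so $\widehat Q$ is the unknot.

Let $\ell$ be a horizontal strand above $Q$, oriented to the right, so that $\tb(\ell)=\rot(\ell)=0$. Let $Q_+$ and $\ell_+$ be the positive stabilizations of $Q$ and $\ell$. Then
\[
\tb(Q_+)=1,\qquad \tb(\ell_+)=-1,\qquad \rot(Q_+)=\rot(\ell_+)=1.
\]
Let $A$ consist of the 1--handle and a Stein 2--handle along $Q_+$, and let $(\Sigma,\zeta)$ be its positive end. Since $Q_+$ generates $\pi_1(S^1\times S^2)$, this is a Mazur cobordism.

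Let $(M,\xi)$ be the result of contact $(+1)$--surgery on $\ell_+\subset\Sigma$. We claim that it is an overtwisted $S^1\times S^2$ with $c_1(\xi)=0$.

Smoothly, $M$ is obtained by $0$--surgery on both $Q$ and $\ell$. In dotted circle notation $\ell$ is a $0$--framed meridian of the dotted circle, and cancels it. So $M$ is $0$--surgery on $\widehat Q$, that is, $S^1\times S^2$.

Take another horizontal strand $\ell'$ above $\ell_+$. The two cobound an annulus which misses $Q_+$ and induces the $0$--framing on both. After the surgery, $\ell'$ therefore bounds a disk which induces its contact framing, and so $\xi$ is overtwisted.

The belt sphere of the 1--handle meets each of $Q_+$ and $\ell_+$ algebraically once. Hence their meridians add up to zero in $H_1(M)$, and \eqref{e:euler} gives $c_1(\xi)=0$. This proves the claim.

It follows that $\xi$ induces the same spin$^c$ structure as $\xi_{st}$. By Theorem~\ref{t:ot},
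\[
(M,\xi)\cong(S^3,\xi_0)\#(S^1\times S^2,\xi_{st})
\]
for some overtwisted $\xi_0$. So $(M,\xi)$ is obtained from $(S^3,\xi_0)$ by attaching a Stein 1--handle. A Stein 2--handle undoes the $(+1)$--surgery and leads back to $(\Sigma,\zeta)$. Let $B$ be the union of these two handles. Since $\Sigma$ is a homology sphere, the attaching circle generates $H_1(M)=\pi_1(M)$, and $B$ is a Mazur cobordism. Finally, $A$ and $B$ are homology cobordisms, so $\theta(\xi_0)=\theta(\zeta)=\theta(\xi_{st})$. Thus $(S^3,\xi_0)=O$.
\end{proof}

Put
\[
C=D^4\cup A,\qquad C'=D^4\cup B.
\]
Both are contractible with boundary $\Sigma$, and $C$ is a Stein filling of $(\Sigma,\zeta)$. By Freedman's theorem \cite{Fr}, \cite[\S11.1]{FQ}, the identity of $\Sigma$ extends to a homeomorphism $C\to C'$.

Two Stein cobordisms with the same negative end can be attached one after the other, because their attaching spheres can be made disjoint. This is the stacking construction of \cite[Theorem~1.1]{La}; compare \cite{CoE}. We need to carry it out without destroying the Mazur condition, and the next lemma serves this purpose.

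\begin{lem}\label{l:finger}
Let $K$ and $L$ be disjoint Legendrian knots in a contact 3--manifold $M$. Let $c\subset M\setminus L$ be a loop which is freely homotopic to $K$ in $M$. Then $K$ is Legendrian isotopic in $M$ to a knot which is disjoint from $L$ and freely homotopic to $c$ in $M\setminus L$.
\end{lem}

\begin{proof}
The kernel of $\pi_1(M\setminus L)\to\pi_1(M)$ is normally generated by a meridian $\mu$ of $L$. So it is enough to realize, up to homotopy in $M\setminus L$, the band sum of $K$ with $\mu^{\pm1}$ along an arbitrary path $\gamma$ from $K$ to $L$.

We may take $\gamma$ to be an embedded Legendrian arc, with interior disjoint from $K\cup L$, which is not tangent to $K$ or $L$ at its ends. After small isotopies, a neighbourhood of $\gamma$ is the box $[-\epsilon,1+\epsilon]\times[-\epsilon,\epsilon]^2$ with contact form $dz-y\,dx$, in which
\[
\gamma=[0,1]\times\{(0,0)\},\qquad K=\{x=z=0\},\qquad L=\{x=1,\ z=0\}.
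\]
Choose $0<y_0<\delta\ll\epsilon$ and a smooth even function $f$, supported in $(-\delta,\delta)$, such that
\[
\int f=0,\qquad -\epsilon<f<1+\epsilon,\qquad f>1\ \text{for}\ |y|<y_0,\qquad f<1\ \text{for}\ |y|>y_0.
\]
Put $g(y)=yf(y)-\int_0^yf$. Then $g$ is supported in $(-\delta,\delta)$, $|g|<\epsilon$ and $g'=yf'$. Hence the curves
\[
y\mapsto(sf(y),\,y,\,sg(y)),\qquad 0\leq s\leq1,
\]
define a Legendrian isotopy of $K$ supported in the box. The last curve meets the plane $x=1$ only at $y=\pm y_0$, and $g(y_0)<0<g(-y_0)$. So it misses $L$ and winds once around it.

The sign of the winding changes if the orientation of $L$ in the model is reversed. That orientation is determined by the side, within the contact plane, from which $\gamma$ arrives at $L$, and we are free to choose this side. Thus both signs occur.
\end{proof}

In the following lemma $M_-$ may be disconnected. A Mazur cobordism from $M_-$ is then a Mazur cobordism on one component and a product on the others.

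\begin{lem}\label{l:exchange}
Let $U$ be a Stein cobordism from $M_-$ to $M_+$ built from 1-- and 2--handles, and let $E$ be a Stein Mazur cobordism from $M_-$ to $N$. Then there are a Stein Mazur cobordism $R$ from $M_+$ to a contact manifold $N'$, and a Stein cobordism $U'$ from $N$ to $N'$, such that $U\cup R$ and $E\cup U'$ are diffeomorphic relative to the boundary.
\end{lem}

\begin{proof}
By induction we may assume that $U$ consists of one handle $h$. Let $e$ be the 1--handle of $E$, and let $M^e$ be the result of attaching it to $M_-$. Let $K\subset M^e$ be the attaching circle of the 2--handle of $E$. It is homotopic to a circle $c$ which runs once over $e$.

After an isotopy, the attaching sphere $S$ of $h$ misses the feet of $e$. It then lies in $M^e$, and we may assume that it misses $K$ and $c$. We can also arrange that $K$ is homotopic to $c$ in $M^e\setminus S$. If $S$ is a pair of points this holds by general position. If $S$ is a knot it follows from Lemma~\ref{l:finger}, since a Legendrian isotopy of $K$ in $M^e$ does not change $E$.

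Take the attaching region of $h$ so small that it misses $K$ and this homotopy. The three handles can now be attached in either order. Attaching $h$ last gives $E\cup U'$. Attaching $h$ first gives $U\cup R$, where $R$ consists of $e$ and the 2--handle along $K$. The homotopy from $K$ to $c$ survives the surgery along $S$, so $R$ is a Mazur cobordism.
\end{proof}

If $O$ is a component of the negative end of a cobordism $U$, we write $\widehat U$ for the smooth manifold obtained by filling that component with $D^4$.

\begin{prop}\label{p:remove}
Let $U$ be a connected Stein cobordism from $Y_-\sqcup O$ to $Y_+$, where $Y_-$ may be empty. Then there are a Stein Mazur cobordism $R$ from $Y_+$ to a contact manifold $Y'$, and a Stein cobordism $Z$ from $Y_-$ to $Y'$, such that $Z$ is homeomorphic to $\widehat U\cup R$ relative to the boundary.
\end{prop}

\begin{proof}
Any 0--handles of $U$ can be cancelled against 1--handles. Apply Lemma~\ref{l:exchange}, taking for $E$ the cobordism $B$ on $O$ and the product on $Y_-$. We obtain $R$, together with a Stein cobordism $U'$ from $Y_-\sqcup(\Sigma,\zeta)$ to $Y'$ such that
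\[
\widehat U\cup R\cong C'\cup_\Sigma U'.
\]
Define $Z=C\cup_\Sigma U'$. This is a Stein cobordism from $Y_-$ to $Y'$, because $C$ is a Stein filling of $(\Sigma,\zeta)$. The homeomorphism $C\to C'$ extends by the identity of $U'$.
\end{proof}

Conversely, introducing one overtwisted sphere is enough to make a formal Stein cobordism genuine.

\begin{lem}\label{l:introduce}
Let $X$ be a connected almost complex cobordism from a contact 3--manifold $(Y_-,\xi_-)$, possibly empty, to $(Y,\eta)$, without 3-- and 4--handles. Let $\eta_{ot}$ be the overtwisted structure homotopic to $\eta$. Then there is a Stein cobordism $U$ from $(Y_-,\xi_-)\sqcup O$ to $(Y,\eta_{ot})$ with $\widehat U\cong X$.
\end{lem}

\begin{proof}
If $Y_-$ is empty, we may assume that $X$ has a single 0--handle. The plane field on its boundary is homotopic to $\xi_{st}$, so Theorem~\ref{t:CE} applies to its complement, with negative end $O$.

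Otherwise we may assume that $X$ has no 0--handles. Join $Y_-$ to $O$ by a Stein 1--handle. The resulting contact structure on $Y_-\#S^3=Y_-$ is overtwisted and homotopic to $\xi_-$. By Theorem~\ref{t:CE} we can continue with a Stein structure on $X$. In $\widehat U$ the ball cancels the 1--handle.
\end{proof}

\section{Proofs of Theorems~\ref{t:main}, \ref{t:fillable} and~\ref{t:classes}}\label{s:proofs}

\subsection*{Proof of Theorem~\ref{t:main}}

Lemma~\ref{l:introduce} gives Stein cobordisms $U_i$ from $(Y_i,\xi_i)\sqcup O$ to $(Y,\eta_{ot})$ with $\widehat U_i\cong X_i$. By Theorem~\ref{t:ot} the positive end is the same contact manifold for every $i$.

For $j=0,\ldots,k$ we construct a composition $R^{(j)}$ of $j$ Stein Mazur cobordisms, from $(Y,\eta_{ot})$ to a contact manifold $Y^{(j)}$. Along with it we construct, for each $i\leq j$, a Stein cobordism $Z_i^{(j)}$ from $(Y_i,\xi_i)$ to $Y^{(j)}$ which is homeomorphic to $X_i\cup R^{(j)}$ relative to the boundary.

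Let $R^{(0)}$ be the product. Given $R^{(j-1)}$, apply Proposition~\ref{p:remove} to the Stein cobordism $U_j\cup R^{(j-1)}$. This gives a Stein Mazur cobordism $R_j$ from $Y^{(j-1)}$ to a contact manifold $Y^{(j)}$. It also gives a Stein cobordism $Z_j^{(j)}$ from $(Y_j,\xi_j)$ to $Y^{(j)}$, homeomorphic to $X_j\cup R^{(j-1)}\cup R_j$ relative to the boundary. Set
\[
R^{(j)}=R^{(j-1)}\cup R_j,\qquad Z_i^{(j)}=Z_i^{(j-1)}\cup R_j\quad(i<j).
\]
These have the required properties, and the case $j=k$ is the theorem. \qed

\subsection*{Proof of Theorem~\ref{t:fillable}}

By Theorem~\ref{t:EH} there is a Stein cobordism $U$ from $O$ to the given manifold $(Y,\xi)$. Apply Proposition~\ref{p:remove} with $Y_-=\emptyset$. It provides a Stein Mazur cobordism $R$ from $(Y,\xi)$, together with a Stein filling $Z$ of the positive end of $R$. \qed

\subsection*{Proof of Theorem~\ref{t:classes}}

We first observe that almost complex homology cobordisms can be reversed. Let $(X,J)$ be one, from $(Y_0,\eta_0)$ to $(Y_1,\eta_1)$, and choose a Hermitian metric. Since $\chi(X)=0$, there is a nowhere vanishing vector field $v$ which is the inward normal along $Y_0$ and the outward normal along $Y_1$. Write $TX=\mathbb Cv\oplus(\mathbb Cv)^\perp$, and change the sign of $J$ on the first summand. The new structure induces the opposite orientation on $X$ and has the same oriented complex tangencies along the boundary. It makes $-X$ an almost complex cobordism from $(Y_1,\eta_1)$ to $(Y_0,\eta_0)$.

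Thus almost complex homology cobordism is an equivalence relation. Stein and Liouville cobordisms are almost complex, so the condition in the theorem is necessary.

Conversely, let $X$ be an almost complex homology cobordism from $(Y_0,\xi_0)$ to $(Y_1,\xi_1)$. Choose a handle decomposition relative to $Y_0$ with handles of index 1, 2 and 3, and let $r$ be the number of 1--handles. The handle complex is acyclic. After handle slides, the boundaries of $r$ of the 2--handles therefore form a basis of the group of 1--chains. Let $X_0$ consist of the 1--handles and these $r$ 2--handles. It is a homology cobordism from $Y_0$ to a 3--manifold $Y$. Let $\eta$ be the plane field induced on $Y$.

The rest of $X$ is a homology cobordism from $Y$ to $Y_1$ built from 2-- and 3--handles. Reversing it, we get an almost complex homology cobordism $X_1$ from $(Y_1,\xi_1)$ to $(Y,\eta)$ built from 1-- and 2--handles. Theorem~\ref{t:main}, applied to $X_0$ and $X_1$, yields Stein cobordisms with a common positive end. They are homeomorphic to the homology cobordisms $X_i\cup R$. This proves the first assertion. It also shows that Stein homology cobordisms and Liouville homology cobordisms each generate the relation of almost complex homology cobordism.

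Finally, to a contact homology sphere associate the pair
\[
\Bigl([Y],\ \tfrac14\bigl(\theta(\xi)+2\bigr)\Bigr)\in\Theta^3_\Z\oplus\Z.
\]
This pair is an invariant of the equivalence class and is additive under connected sum. By Theorem~\ref{t:ot} it takes every value. Suppose that $(Y_0,\xi_0)$ and $(Y_1,\xi_1)$ give the same pair, and let $X$ be a homology cobordism between them. Since $H^*(X,Y_0)=0$, the almost complex structure determined by $\xi_0$ extends over $X$. The plane field it induces on $Y_1$ has invariant $\theta(\xi_0)=\theta(\xi_1)$, so it is homotopic to $\xi_1$. Hence the two contact manifolds are equivalent. \qed

\section{Proof of Theorem~\ref{t:caps}}\label{s:caps}

We shall give the boundary of a contractible Stein domain a second Stein filling, which has $b_2^+=2$ but contains a large configuration of spheres.

For $n\geq10$ let $M_n$ be the plumbing of $n$ spheres $S_1,\ldots,S_n$ of square $-2$ along the star--shaped tree whose three legs have $1$, $2$ and $n-4$ vertices. Realizing the attaching circles as Legendrian unknots with $\tb=-1$ makes $M_n$ a Stein domain with $c_1=0$.

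\begin{lem}\label{l:plumbing}
The form on $H_2(M_n)$ has $b_2^+=1$ and $b_2^-=n-1$. Moreover, two 2--handles can be attached to $M_n$ so that the result $P_n$ has boundary $S^3$ and $b_2^+(P_n)=2$, and so that $P_n\setminus\operatorname{int}M_n$ is an almost complex cobordism from the contact boundary of $M_n$ to $(S^3,\xi_{st})$.
\end{lem}

\begin{proof}
Add a vertex of weight $-1$ at the end of the long leg. Blowing down along that leg and then at the central vertex leaves the chain $(-1,-1,-2)$. Two more blow--downs leave a single vertex of weight $+1$. So the enlarged plumbing is a punctured $\CP^2\#n\overline{\CP}{}^2$.

Let $c$ be the characteristic class with $c(S)=S\cdot S+2$ on every sphere $S$ of the enlarged plumbing. This condition is preserved by blowing down, so $c^2=9-n<0$. The class $c$ vanishes on $S_1,\ldots,S_n$, which therefore span its orthogonal complement over $\R$. This gives the first assertion.

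Let $P_n$ be obtained by adding a further, isolated, vertex of weight $+1$, and extend $c$ by the value $1$ on it. Since $P_n$ is a simply connected 2--handlebody, homotopy classes of almost complex structures on it correspond to characteristic classes, and the same holds for $M_n$. So $c$ defines an almost complex structure on $P_n$, which we may assume to agree on $M_n$ with the Stein structure. On the boundary we have
\[
\theta=(10-n)-2(n+3)-3(2-n)=-2,
\]
and so the induced plane field is homotopic to $\xi_{st}$.
\end{proof}

The use of reflections to control exceptional classes in the next proof goes back to Friedman and Morgan \cite{FM}.

\begin{lem}\label{l:bound}
If a closed symplectic 4--manifold $X$ with $b_2^+(X)>1$ contains $M_n$ as a smooth oriented submanifold, then $n\leq5\,b_2^+(X)+5$.
\end{lem}

\begin{proof}
Write $X=X_0\#r\overline{\CP}{}^2$ with $X_0$ minimal symplectic, and let $E_1,\ldots,E_r$ be the exceptional classes. By Taubes \cite{Ta1,Ta2}, the canonical class $K_0$ of $X_0$ is a Seiberg--Witten basic class and $K_0^2\geq0$. By the blow--up formula \cite{FS}, all the classes $K_0\pm E_1\pm\cdots\pm E_r$ are basic for $X$. So $2E_j$ is a difference of two basic classes. The basic classes form a finite set which is preserved by orientation--preserving diffeomorphisms. Hence each $E_j$ has a finite orbit under such diffeomorphisms.

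Let $\Lambda\subset H_2(X;\R)$ be the span of the $S_i$. The reflections $x\mapsto x+(x\cdot S_i)S_i$ are induced by Dehn twists along the spheres. They generate a group $G$ which preserves the splitting $\Lambda\oplus\Lambda^\perp$. We claim that $E_j\in\Lambda^\perp$.

Otherwise, the projection $x$ of $E_j$ to $\Lambda$ is a nonzero vector with finite $G$--orbit. Since $\Lambda$ is nondegenerate, $x\cdot S_i\neq0$ for some $i$. The span of the orbit then contains $S_i$, and since the tree is connected it equals $\Lambda$. So $G$ acts on $\Lambda$ through a finite group, and it preserves a Euclidean inner product $\langle\ ,\ \rangle$. Invariance under the reflections gives
\[
\langle S_i,y\rangle=-\tfrac12\langle S_i,S_i\rangle\,(S_i\cdot y)\qquad(y\in\Lambda).
\]
Applying this to adjacent vertices shows that $\langle S_i,S_i\rangle$ does not depend on $i$. Then the intersection form on $\Lambda$ is negative definite, contrary to Lemma~\ref{l:plumbing}.

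Thus $\Lambda\subset H_2(X_0;\R)$, and $b_2^-(X_0)\geq n-1$. We conclude that
\[
0\leq K_0^2=4-4b_1(X_0)+5b_2^+(X_0)-b_2^-(X_0)\leq5\,b_2^+(X)+5-n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:caps}]
Assume $N\geq0$ and put $n=5N+15$. By Lemmas~\ref{l:plumbing} and~\ref{l:introduce} there is a Stein cobordism $U$ from $\del M_n\sqcup O$ to $O$ with $M_n\cup\widehat U\cong P_n$. Follow it by the cobordism $B$, and apply Proposition~\ref{p:remove} to $U\cup B$. We obtain a Stein Mazur cobordism $R$ from $(\Sigma,\zeta)$ to a contact homology sphere $(Y',\xi')$, and a Stein cobordism $Z$ from $\del M_n$ to $(Y',\xi')$. Hence $(Y',\xi')$ has the two Stein fillings
\[
C_N=C\cup R\qquad\text{and}\qquad W=M_n\cup Z.
\]
The second is homeomorphic to $P_n\cup B\cup R$, so $b_2^+(W)=2$.

The first is obtained from $D^4$ by attaching two Mazur cobordisms, so it is contractible. Homotopic circles in a 4--manifold are isotopic, and therefore both pairs of handles cancel in $C_N\times[0,1]$. Thus $C_N\times[0,1]\cong D^5$, and $C_N$ embeds smoothly in $\R^4$.

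Now let $V$ be a strong concave filling of $(Y',\xi')$. After rescaling and inserting a piece of the symplectization, $X=W\cup V$ is a closed symplectic 4--manifold which contains $M_n$. Since $Y'$ is a homology sphere, $b_2^+(X)=b_2^+(V)+2$. Lemma~\ref{l:bound} gives
\[
5N+15\leq5\,b_2^+(V)+15,
\]
that is, $b_2^+(V)\geq N$. If $C_N$ embeds symplectically in a closed 4--manifold, then the closure of its complement is such a concave filling, and it has the same $b_2^+$ as the closed manifold. This gives the last assertion.
\end{proof}

\end{document}
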